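\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\1}{\mathds{1}}
\newcommand{\ot}{\otimes}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\ket}[1]{|#1\rangle}\newcommand{\bra}[1]{\langle#1|}
\newcommand{\proj}[1]{|#1\rangle\!\langle#1|}
\newcommand{\PT}[1]{^{\mathsf{T}_{#1}}}

\title{Exponential strong converse for classical communication\\ over every quantum broadcast channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

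\begin{document}
\maketitle

\begin{abstract}
We study classical communication over finite-dimensional quantum network channels at rates outside the capacity region.
First, for every quantum broadcast channel, we prove that the success probability decays exponentially at every rate vector outside the capacity region. Entangled codewords, any number of receivers and common messages are allowed.
Second, we make this quantitative. A code of any length $n$ with success probability $2^{-n\delta}$ has its rates within $\delta+9\sqrt\delta\log d$ of the capacity region, where $d$ is the largest output dimension of a receiver. The term $\sqrt\delta\log d$ is optimal up to a universal factor.
Third, we prove a bound of the same form for classical-quantum multi-access channels under average error.
As applications, we strengthen the semidefinite programming bound of Xie, Wang and Duan, and obtain single-letter strong converse regions for Hadamard and symmetric erasure broadcast channels.
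\end{abstract}

\section{Introduction}

A basic question about a noisy channel is whether its capacity is a sharp threshold. The Holevo--Schumacher--Westmoreland (HSW) theorem \cite{Hol,SW} gives the largest rate at which classical messages can be sent over a quantum channel with vanishing error. A strong converse says that the error tends to one at all higher rates. For classical-quantum channels this was shown in \cite{ON,Win99}. For arbitrary point-to-point channels it was shown only recently, in exponential form, by Beigi and Tomamichel \cite{BT} and by Cheng and Tomamichel \cite{CT}. Schmitt \cite{Sch} gave another proof.

Less is known for broadcast channels. In the classical case, the exponential strong converse is due to Oohama \cite{Ooh} for degraded channels and to Kosut and Kliewer \cite{KK} in general. Quantum broadcast channels were introduced in \cite{YHD}, and the capacity region of the Hadamard class was found in \cite{WDW}. For degraded channels with classical input, Cheng, Datta and Rouz\'e \cite{CDR} proved a strong converse outside the outer bound of \cite{YHD}. For a general channel $\cN$ with two receivers, Xie, Wang and Duan \cite[Theorem~7]{XWD} proved a strong converse in a half-plane $R_1+R_2>C_g(\cN)$, where $C_g$ is given by a semidefinite program (SDP). Applying \cite{BT,CT} to each receiver and to the pair gives three more half-planes. All four together can leave a large gap to the capacity region (Section~\ref{sec:compare}).

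For multi-access channels with classical inputs and quantum output, Winter \cite{Win01} determined the capacity region. Ahlswede and Cai \cite{AC} proved the strong converse using the wringing method of \cite{Due,Ahl}. For classical channels with two senders, Kosut \cite{Kos} showed that at fixed error the rates exceed the capacity region by $O(1/\sqrt n)$.

In this paper we close the gap for all quantum broadcast channels. If a rate vector is at $\ell_\infty$ distance $\Delta$ from the capacity region, then every code of length $n$ has success probability
\begin{equation}\label{eq:intro}
p_s\le 2^{-n\min\{\Delta/10,\ \Delta^2/(10\log d)^2\}} .
\end{equation}
Hence the strong converse region is the complement of the capacity region, up to the boundary. To our knowledge, the optimal order $\Delta^2/\log^2 d$ is new even for a general channel with one receiver. For comparison, the polynomial approximation used in \cite{BT} loses a rate of order $\sqrt\delta\log(d/\delta)$ at success probability $2^{-n\delta}$, whereas we lose $O(\sqrt\delta\log d)$ for $\delta\le1$.

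Our main tool is a reverse hypercontractive inequality for entangled channel inputs (Proposition~\ref{prop:key}). The idea of smoothing a decoder and inserting it in the variational formula for relative entropy is due to Liu, van Handel and Verd\'u \cite{LHV}. It was carried over to product quantum states in \cite{BDR,CDR}. From \cite{BT} we take the use of top eigenvectors and of the projector onto the range of the Stinespring isometry. The new step is to reach this projector by complex interpolation from product unitaries, which we control by operator concavity.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:bc} treats broadcast channels and compares the result with earlier bounds. Section~\ref{sec:mac} treats multi-access channels, and Section~\ref{sec:last} states what remains open.

\section{Preliminaries}\label{sec:prelim}

All systems are finite-dimensional, $d_A$ is the dimension of $A$, and $\log$ is binary. We omit identity factors, write $\psi=\proj\psi$ for a unit vector $\ket\psi$, and put $[K]=\{1,\dots,K\}$. A channel $\cE$ has adjoint $\cE^\dagger$ and unnormalized Choi matrix $J_\cE$. For $0<s\le1$, the function $x^s$ is operator monotone and operator concave.

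For states $\rho,\sigma$ and an operator $S>0$,
\begin{equation}\label{eq:var}
D(\rho\|\sigma)\ge\Tr(\rho\log S)-\log\Tr(\sigma S).
\end{equation}
This follows from the classical variational formula after measuring in an eigenbasis of $S$. Consider a state $\sum_z p_z\proj z_Z\ot\rho_{z,B}$ and a POVM $\{S_z\}$ with $S_z>0$ whenever $p_z>0$. Apply \eqref{eq:var} to each term of $I(Z;B)=\sum_zp_zD(\rho_z\|\rho_B)$. Since $-\sum_zp_z\log\Tr(\rho_BS_z)\ge H(Z)$, we obtain
\begin{equation}\label{eq:logloss}
H(Z|B)\le-\sum_zp_z\Tr(\rho_z\log S_z).
\end{equation}

For $0<\theta<1$ we use the depolarizing map on a system $B$,
\begin{equation}
\Phi_\theta(X)=\frac{X+\eta\,\Tr(X)\,\1_B/d_B}{1+\eta},\qquad \eta:=2\pi\theta .
\end{equation}
It is unital and completely positive, so $\Phi_\theta^{\ot n}$ maps POVMs to POVMs. Also $\Phi_\theta^{\ot n}(T)>0$ for every nonzero $T\ge0$.

\section{Classical communication over quantum broadcast channels}\label{sec:bc}

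Let $\cN_{A\to B_1\cdots B_L}$ be a broadcast channel with marginal channels $\cN_\ell$ from $A$ to $B_\ell$, and put $d=\max\{2,d_{B_1},\dots,d_{B_L}\}$. The sender holds $K$ independent uniform messages. Message $j$ must be decoded by every receiver in a nonempty set $\cL_j\subseteq[L]$. The setting of \cite{XWD} is $K=L=2$ with $\cL_j=\{j\}$.

\subsection{Codes and capacity region}

A code of length $n$ and size $(m_1,\dots,m_K)$ assigns a state $\rho_w$ on $A^n$ to each $w\in\cW=\mathbb Z_{m_1}\times\dots\times\mathbb Z_{m_K}$. Its rates are $R_j=\frac1n\log m_j$. Receiver $\ell$ measures $B_\ell^n$ and estimates the messages intended for it. Let $\{\Lambda^{\ell,j}_a\}_a$ be the POVM on $B_\ell^n$ that describes its estimate of message $j$. Let $T_w$ be the POVM element of the event that all estimates agree with $w$. Then
\begin{equation}\label{eq:dom}
0\le T_w\le\Lambda^{\ell,j}_{w_j}\qquad\text{for all } j\in[K],\ \ell\in\cL_j .
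\end{equation}

\begin{defi}\label{def:region}
The success probability of a code is $p_s=|\cW|^{-1}\sum_w\Tr(\cN^{\ot n}(\rho_w)T_w)$. For $R\in[0,\infty)^K$, let $f_n(R)$ be the largest success probability of a code of length $n$ with $m_j=\lceil2^{nR_j}\rceil$. The capacity region $\cC(\cN)$ is the closure of $\{R:f_n(R)\to1\}$. We call $R$ a strong converse rate vector if $f_n(R)\to0$. We write
\[
\Delta(R)=\min_{R'\in\cC(\cN)}\|R-R'\|_\infty .
\]
\end{defi}

The region $\cC(\cN)$ contains $0$ and is closed under decreasing coordinates, so $\Delta$ is nondecreasing in each $R_j$. By the union bound, $\cC(\cN)$ depends only on the marginal channels.

\subsection{Reverse hypercontractivity for entangled inputs}

In this subsection $B$ is a single output system, $d\ge\max\{2,d_B\}$ and $s=1/\log d$. Thus $0<s\le1$ and $d^{2s}=4$. We first show that depolarizing noise absorbs a small rotation that couples each copy of $B$ to an environment.

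\begin{lem}\label{lem:rot}
Let $\Pi$ be a projector on $BE$, let $\Pi^\perp=\1-\Pi$, and let $U=\Pi+e^{i\varphi}\Pi^\perp$ with $|\varphi|\le\pi\theta$. For every $T\ge0$ on $B^n$,
\begin{equation}
U^{\ot n}\,(T^s\ot\1_{E^n})\,(U^\dagger)^{\ot n}\le(1+\eta)^{2n}\,\big(\Phi_\theta^{\ot n}(T)\big)^s\ot\1_{E^n}.
\end{equation}
\end{lem}

\begin{proof}
Let a subscript $i$ denote action on the $i$th copy. Take $X\ge0$ on $B^n$ and put $Y=(\1_{B_i}/d_B)\ot\Tr_{B_i}X$. The operator $Y$ is the average of the conjugates of $X$ by the $d_B^2$ Weyl operators on $B_i$, one of which is the identity. So $X\le d^2Y$, and operator monotonicity gives $X^s\le4Y^s$. Since $Y^s$ acts trivially on $B_iE_i$, it commutes with $\Pi_i^\perp$. Therefore
\[
\Pi_i^\perp X^s\Pi_i^\perp\le4Y^s .
\]
Write $U_i=\1+\epsilon\Pi_i^\perp$, where $|\epsilon|=|e^{i\varphi}-1|\le\eta/2$. Any two operators $a,b$ satisfy
\[
(a+b)(a+b)^\dagger\le(1+\eta)aa^\dagger+(1+1/\eta)bb^\dagger .
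\]
Taking $a=X^{s/2}$ and $b=\epsilon\Pi_i^\perp X^{s/2}$, we get
\[
U_iX^sU_i^\dagger\le(1+\eta)(X^s+\eta Y^s)\le(1+\eta)^2\Big(\frac{X+\eta Y}{1+\eta}\Big)^s=(1+\eta)^2\big(\Phi_{\theta,i}(X)\big)^s .
\]
The second inequality is operator concavity. Apply this for $i=1,\dots,n$ in turn, with $X=\Phi_{\theta,i-1}\cdots\Phi_{\theta,1}(T)$.
\end{proof}

\begin{prop}\label{prop:key}
Let $\cE_{A\to B}$ be a channel, let $0\le T\le\1$ act on $B^n$, and let $0<\theta<1$. Suppose a unit vector $\ket\psi$ on $A^n$ and a number $\lambda>0$ satisfy
\begin{equation}\label{eq:hyp}
(\cE^{\ot n})^\dagger(T)\ge\lambda\,\psi .
\end{equation}
Then
\begin{equation}\label{eq:key}
-\Tr\big(\cE^{\ot n}(\psi)\log\Phi_\theta^{\ot n}(T)\big)\le\Big(20n\theta+\frac1\theta\log\frac1\lambda\Big)\log d .
\end{equation}
\end{prop}

\begin{proof}
Let $V_{A\to BE}$ be a Stinespring isometry of $\cE$. Put $\Pi=VV^\dagger$ and $U(z)=\Pi+z\Pi^\perp$. By \eqref{eq:hyp} we have $T\ne0$, so $S:=\Phi_\theta^{\ot n}(T)>0$.

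We interpolate in the manner of Stein \cite{Ste}. On the open unit disc define the holomorphic functions
\[
h(z)=\frac1{2\pi}\int_{-\pi\theta}^{\pi\theta}\frac{e^{i\varphi}+z}{e^{i\varphi}-z}\,d\varphi,\qquad
F(z)=S^{-sh(z)/2}\,U(z)^{\ot n}\,T^{1/2}.
\]
We have $h(0)=\theta$, and $\operatorname{Re}h$ is the Poisson integral of the indicator of the arc $|\varphi|<\pi\theta$. Hence $0\le\operatorname{Re}h\le1$, and the radial limit of $\operatorname{Re}h$ is $1$ on this arc and $0$ outside its closure. Imaginary powers of $S$ are unitary, so
\[
\|F(z)\|=\big\|S^{-s\operatorname{Re}h(z)/2}\,U(z)^{\ot n}\,T^{1/2}\big\| ,
\]
and this operator norm is bounded on the disc.

Outside the closed arc, the radial limit of $\|F\|^2$ is $\|T\|\le1$, because $U(e^{i\varphi})$ is unitary. On the arc the limit is
\[
\big\|S^{-s/2}\,U(e^{i\varphi})^{\ot n}\,T\,(U(e^{i\varphi})^\dagger)^{\ot n}\,S^{-s/2}\big\|\le(1+\eta)^{2n},
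\]
by $T\le T^s$ and Lemma~\ref{lem:rot}. The function $\log\|F\|$ is subharmonic and bounded above. We use its mean value inequality on circles of radius tending to $1$, together with Fatou's lemma. As the arc is a fraction $\theta$ of the circle, this gives
\begin{equation}\label{eq:upper}
\|F(0)\|^2\le(1+\eta)^{2n\theta}.
\end{equation}

Now put $\ket v=V^{\ot n}\ket\psi$. Conjugating \eqref{eq:hyp} by $V^{\ot n}$ gives $\Pi^{\ot n}T\,\Pi^{\ot n}\ge\lambda\proj v$. Since $U(0)=\Pi$,
\begin{equation}\label{eq:lower}
\|F(0)\|^2=\big\|S^{-s\theta/2}\,\Pi^{\ot n}T\,\Pi^{\ot n}S^{-s\theta/2}\big\|\ge\lambda\bra vS^{-s\theta}\ket v\ge\lambda\,2^{-s\theta\bra v\log S\ket v},
\end{equation}
where the last step is Jensen's inequality. Combining \eqref{eq:upper} and \eqref{eq:lower},
\[
-\bra v\log S\ket v\le\frac1s\Big(2n\log(1+\eta)+\frac1\theta\log\frac1\lambda\Big).
\]
The marginal of $\proj v$ on $B^n$ is $\cE^{\ot n}(\psi)$, and $2\log(1+\eta)\le4\pi\theta/\ln2<20\theta$. This proves \eqref{eq:key}.
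\end{proof}

Condition \eqref{eq:hyp} is preserved when $T$ increases. By \eqref{eq:dom}, one input vector can therefore serve all receivers at once.

\subsection{Strong converse for the capacity region}

We need the following standard inner bound, in which each message is decoded while the others are treated as noise.

\begin{lem}\label{lem:inner}
Let $W=(W_1,\dots,W_K)$ be a finite random variable with independent components, and let the input to $\cN^{\ot N}$ be a state $\rho_W$ depending on $W$. Then the vector with components $\frac1N\min_{\ell\in\cL_j}I(W_j;B_\ell^N)$ belongs to $\cC(\cN)$.
\end{lem}

\begin{proof}
Use $b$ blocks of length $N$. Independently for each $j$, draw a codebook of words of length $b$ with i.i.d.\ letters distributed as $W_j$. Take its rate per block below $\min_{\ell\in\cL_j}I(W_j;B_\ell^N)$, or take a single word if this minimum is zero. In each block, send the state $\rho_w$ indexed by the current letters of the $K$ selected words.

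Fix $j$ and $\ell\in\cL_j$, and average over the other codebooks. Receiver $\ell$ then sees the $j$th selected word through the memoryless classical-quantum channel $a\mapsto\mathbb E[\cN_\ell^{\ot N}(\rho_W)\mid W_j=a]$. The random coding form of the HSW theorem \cite{Hol,SW} gives a POVM, depending only on the $j$th codebook, whose expected average error tends to zero as $b\to\infty$.

Choose codebooks for which the sum of these errors over all pairs $(j,\ell)$ tends to zero. Each receiver performs its measurements one after another. By the gentle measurement lemma \cite{Win99} and the union bound, the total error tends to zero. Lengths that are not multiples of $N$ are handled by padding.
\end{proof}

\begin{thm}\label{thm:main}
Let $\cN$ be a quantum broadcast channel. If a code of any length $n$ has rate vector $R$ and success probability $p_s\ge2^{-n\delta}$, then
\begin{equation}\label{eq:main}
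\Delta(R)\le\delta+9\sqrt\delta\,\log d .
\end{equation}
\end{thm}

\begin{proof}
For $\ell\in\cL_j$, \eqref{eq:dom} gives $p_s\le m_j^{-1}\sum_a\Tr\Lambda_a^{\ell,j}\le d^n/m_j$. So $R_j\le\delta+\log d$ for all $j$. Since $0\in\cC(\cN)$, this proves \eqref{eq:main} when $\delta\ge1$.

Assume $\delta<1$ and fix $\delta'\in(\delta,1)$. Repeating the code $k$ times gives a code of length $N=kn$ with the same rates and with success probability at least $2^{-N\delta}$. From now on $\cW$, $T_w$ and $\Lambda_a^{\ell,j}$ refer to this code. We take $k$ so large that $N(\delta'-\delta)\ge1$.

\emph{New codewords.} Let $\lambda_w\le1$ be the largest eigenvalue of $(\cN^{\ot N})^\dagger(T_w)$, with unit eigenvector $\ket{\psi_w}$. The average of $\lambda_w$ is at least $2^{-N\delta}$. Hence the set
\[
\cG=\{w\in\cW:\lambda_w\ge2^{-N\delta'}\}
\]
has density at least $2^{-N\delta}-2^{-N\delta'}\ge2^{-N\delta'}$. By \eqref{eq:dom}, for all $j$ and $\ell\in\cL_j$,
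\[
(\cN_\ell^{\ot N})^\dagger(\Lambda^{\ell,j}_{w_j})\ge(\cN^{\ot N})^\dagger(T_w)\ge\lambda_w\psi_w .
\]
Put $\theta=\sqrt{\delta'}/4$ and define the POVMs $S_a^{\ell,j}=\Phi_\theta^{\ot N}(\Lambda_a^{\ell,j})$. Proposition~\ref{prop:key}, applied to $\cN_\ell$, yields
\begin{equation}\label{eq:good}
-\Tr\big(\cN_\ell^{\ot N}(\psi_w)\log S^{\ell,j}_{w_j}\big)\le9N\sqrt{\delta'}\log d\qquad\text{for every }w\in\cG .
\end{equation}

\emph{Independent messages.} The set $\cG$ need not be a product set. We correct this by a covering argument, in the spirit of Willems' reduction for classical broadcast channels \cite{Wil}. Let $r=\lceil2^{N\delta'}(1+\ln|\cW|)\rceil$, and draw $g_1,\dots,g_r$ independently and uniformly from the group $\cW$. A fixed point lies in none of the translates $\cG+g_\nu$ with probability at most $(1-2^{-N\delta'})^r<1/|\cW|$. We can therefore fix $r$ translates that cover $\cW$.

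Let $W$ be uniform on $\cW$, so that its components are independent. Let $\nu$ be the first index with $Z:=W-g_\nu\in\cG$, and use $\psi_Z$ as the channel input. Since $W_j$ is a function of the classical pair $(Z_j,\nu)$, for $\ell\in\cL_j$ we have
\[
H(W_j|B_\ell^N)\le\log r+H(Z_j|B_\ell^N)\le\log r+9N\sqrt{\delta'}\log d .
\]
The second inequality is \eqref{eq:logloss} for the POVM $\{S_a^{\ell,j}\}_a$, combined with \eqref{eq:good} averaged over $Z$. As $H(W_j)=NR_j$, it follows that
\[
R_j-\frac{\log r}N-9\sqrt{\delta'}\log d\le\frac1NI(W_j;B_\ell^N)\le R_j .
\]
Lemma~\ref{lem:inner} now gives $\Delta(R)\le\frac1N\log r+9\sqrt{\delta'}\log d$. Since $\ln|\cW|$ is linear in $N$, we have $\frac1N\log r\to\delta'$ as $k\to\infty$. Letting $\delta'$ decrease to $\delta$ completes the proof.
\end{proof}

\begin{coro}\label{cor:sc}
For every quantum broadcast channel, every $R$ and every $n\ge1$,
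\begin{equation}\label{eq:exp}
f_n(R)\le2^{-n\min\{\Delta(R)/10,\ \Delta(R)^2/(10\log d)^2\}} .
\end{equation}
In particular, every $R\notin\cC(\cN)$ is a strong converse rate vector. Moreover, every code with error at most $\varepsilon<1$ has
\begin{equation}\label{eq:second}
\Delta(R)\le9\log d\,\sqrt{\frac1n\log\frac1{1-\varepsilon}}+\frac1n\log\frac1{1-\varepsilon}.
\end{equation}
\end{coro}

\begin{proof}
Write $f_n(R)=2^{-n\delta}$. Since $\Delta$ is nondecreasing, \eqref{eq:main} holds for $R$. If $\delta$ were below the minimum in \eqref{eq:exp}, the right side of \eqref{eq:main} would be less than $\Delta(R)/10+9\Delta(R)/10$, a contradiction. For \eqref{eq:second}, take $2^{-n\delta}=1-\varepsilon$ in Theorem~\ref{thm:main}.
\end{proof}

The proof uses the decoders only through \eqref{eq:dom}, which is preserved by repetition. So the same bounds hold, with the same unassisted region $\cC(\cN)$, when the receivers share entanglement. More generally, they hold for any joint measurement in which the marginal POVM of each receiver acts only on that receiver's system.

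\subsection{Optimality and comparison with earlier bounds}\label{sec:compare}

An erasure channel that transmits its input with probability $q$ has classical capacity $q\log d_A$ \cite{BDS}. This channel shows that both the square root and the factor $\log d$ in \eqref{eq:main} are needed, already for one receiver.

\begin{prop}
For every $d\ge3$ there is a channel with output dimension $d$ such that, for every $0<\delta<1$, some rate $R$ has $\Delta(R)=\frac12\sqrt\delta\log(d-1)$ and $f_n(R)\ge2^{-n\delta-o(n)}$.
\end{prop}

\begin{proof}
Take the erasure channel with $d_A=d-1$ and $q=\frac12$. Put $t=(1+\sqrt\delta)/2$ and $R=t\log d_A$. Draw $\lceil d_A^{nt}\rceil$ basis strings independently and uniformly as codewords. Suppose at least $nt$ letters arrive. Then no other codeword matches them with probability at least $(1-d_A^{-nt})^{d_A^{nt}}$, which is at least $\frac14$ for large $n$. At least $nt$ letters arrive with probability $2^{-n(1-h_2(t))-o(n)}$, where $h_2$ is the binary entropy. Finally, $h_2(t)\ge4t(1-t)=1-\delta$.
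\end{proof}

Now consider two receivers $B,C$ with one private message each. The bound of \cite[Theorem~7]{XWD} states that $(R_1,R_2)$ is a strong converse rate pair if $R_1+R_2>C_g(\cN)$, where
\begin{equation}\label{eq:Cg}
C_g(\cN)=\log\min\big\{\Tr Q_{BC}:\ \pm V\le\1_A\ot Q_{BC},\ \pm Y\PT C\le V\PT C,\ \pm Z\PT B\le Y\PT B,\ \pm J_\cN\PT{BC}\le Z\PT A\big\}.
\end{equation}
Here $V,Y,Z$ are Hermitian operators on $ABC$, and $\mathsf T$ denotes partial transposition. This half-plane is disjoint from $\cC(\cN)$, so Corollary~\ref{cor:sc} covers it. In the same way, Corollary~\ref{cor:sc} turns every outer bound on $\cC(\cN)$ into an exponential strong converse bound. In particular we may use Sato's argument \cite{Sat} of varying the joint channel with the marginals fixed, which by itself applies only at small error.

\begin{prop}
Let $C_g^\star(\cN)$ be the minimum of $C_g(\cN')$ over all channels $\cN'$ with the same marginal channels as $\cN$. Then $2^{C_g^\star(\cN)}$ is the value of an SDP, and $f_n(R)$ decays exponentially whenever $R_1+R_2>C_g^\star(\cN)$. We have $C_g^\star(\cN)\le C_g(\cN)$, with strict inequality for some channels.
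\end{prop}

\begin{proof}
In \eqref{eq:Cg}, replace $J_\cN$ by a variable $J'\ge0$ with $\Tr_BJ'=\Tr_BJ_\cN$ and $\Tr_CJ'=\Tr_CJ_\cN$. This is the required SDP. Since $\cC(\cN')=\cC(\cN)$, the cited theorem shows that $R_1+R_2\le C_g^\star(\cN)$ on $\cC(\cN)$. Corollary~\ref{cor:sc} gives the decay.

Partial transposition preserves diagonal entries, so the constraints in \eqref{eq:Cg} imply
\begin{equation}\label{eq:diag}
2^{C_g(\cN)}\ge\sum_{y,z}\max_x\bra{yz}\cN(\proj x)\ket{yz}.
\end{equation}
For a classical channel, the choice $V=Y=Z=J_\cN$ gives equality. Let $\cN$ copy a bit to both receivers and erase each copy independently with probability $\frac12$. Then $C_g(\cN)=\log\frac74$. Erasing both copies together gives the same marginals and the value $\log\frac32$.
\end{proof}

When $\cC(\cN)$ is known, we obtain the exact threshold. For Hadamard broadcast channels, the success probability decays exponentially everywhere outside the single-letter region of \cite{WDW}.

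As an explicit example, let $\cN$ deliver its quantum input to $B$ with probability $q\le\frac12$, to $C$ with probability $q$, and to neither otherwise. A receiver that does not get the input gets an erasure flag. The two marginal channels are equal. So in a reliable code one receiver can decode both messages, by the gentle measurement lemma. Together with time sharing, this gives
\[
\cC(\cN)=\{R\ge0:R_1+R_2\le q\log d_A\},
\]
and the strong converse holds everywhere outside this triangle. In contrast, \eqref{eq:diag} gives $C_g(\cN)\ge\log(2qd_A)$. The ratio of $C_g$ to the true threshold is therefore unbounded over $q$ and $d_A$. The point-to-point theorems of \cite{BT,CT}, applied to $B$, $C$ and $BC$, give a strong converse only outside the square $[0,q\log d_A]^2$. For $q=\frac12$, the bound $C_g$ excludes no point of that square.

\section{Classical communication over classical-quantum multi-access channels}\label{sec:mac}

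Let $\cN(\rho)=\sum_{x\in\cX}\bra x\rho\ket x\,\sigma_x$, where $\cX=\cX_1\times\dots\times\cX_K$ and the $\sigma_x$ are states on $C$. Sender $j$ knows only $w_j$ and controls the $j$th input. The receiver decodes $w$ with a POVM $\{T_w\}$. We define $p_s$, $\cC(\cN)$ and $\Delta$ as in Definition~\ref{def:region}. By Winter's theorem \cite{Win01}, $\cC(\cN)$ consists of the vectors $R\ge0$ with
\begin{equation}\label{eq:winter}
\sum_{j\in J}R_j\le I(X_J;C|X_{J^c}Q)\qquad\text{for all }J\subseteq[K],
\end{equation}
for some inputs $X_1,\dots,X_K$ that are independent given a finite time-sharing variable $Q$.

\begin{thm}\label{thm:mac}
Let $\cN$ be a classical-quantum multi-access channel and let $d=\max\{4,|\cX|,d_C\}$. If a code of any length $n$ has rate vector $R$ and average success probability $p_s\ge2^{-n\delta}$, then
\[
\Delta(R)\le\delta+13\sqrt\delta\,\log d .
\]
\end{thm}

The proof is in Appendix~\ref{app}. As in Corollary~\ref{cor:sc}, the theorem gives an exponent that is at least quadratic near the boundary, and an excess rate $O(1/\sqrt n)$ at fixed error. This sharpens the strong converse of \cite{AC}, and extends the order obtained in \cite{Kos} to quantum outputs and any number of senders.

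\section{Discussion}\label{sec:last}

We have shown that the capacity region of every finite-dimensional quantum broadcast channel is a sharp threshold for classical communication, with a finite-length bound of optimal order. The proof needs no single-letter formula for the region and does not provide one. Computable outer bounds such as $C_g^\star$ thus remain useful, and it now suffices to prove them for vanishing error.

Two cases considered in \cite{XWD} are not settled here. The first is that of codes in which the sender also takes part in a non-signalling and PPT-preserving operation. The second is the multi-access channel with quantum inputs, where the eigenvectors $\psi_w$ may be entangled between the senders. Proposition~\ref{prop:key} cannot be applied to the original codewords instead, because \eqref{eq:hyp} cannot be weakened to $\Tr(\cE^{\ot n}(\psi)T)\ge\lambda$. To see this, take the noiseless qubit channel, $T=\proj{0^n}$ and $\ket\psi=(\ket{0^n}+\ket{1^n})/\sqrt2$. The left side of \eqref{eq:key} is then at least $n/2$, while for $\lambda=\frac12$ and $\theta=n^{-1/2}$ the right side is $21\sqrt n$.

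\appendix
\section{Proof of Theorem \ref{thm:mac}}\label{app}

\begin{proof}
The bound $p_s\le d^n/|\cW|$ settles the case $\delta\ge1$, and the case $\delta=0$ follows by a limit. Assume $0<\delta<1$ and put
\[
\theta=\frac{\sqrt\delta}4,\qquad\gamma=\frac{\sqrt\delta}{2\log d}.
\]
The success probability is affine in each codeword and depends only on its diagonal. So we may assume that all codewords are basis strings. Let $x^i(w)\in\cX$ be the joint input at time $i$. Put $\sigma_w=\bigotimes_i\sigma_{x^i(w)}$ and $\lambda_w=\Tr(\sigma_wT_w)$.

\emph{Wringing.} This step is a variant of the arguments in \cite{Ahl,Kos}. For a nonempty product set $\cA=\cA_1\times\dots\times\cA_K\subseteq\cW$, let $\mu(\cA)=|\cA|/|\cW|$ and let $q(\cA)$ be the average of $\lambda_w$ over $\cA$. Choose $\cA$ to maximize $\mu(\cA)^\gamma q(\cA)$, and write $\mu,q$ for its values. Comparison with $\cW$ gives $\mu^\gamma q\ge2^{-n\delta}$. Since $\mu,q,\gamma\le1$,
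\begin{equation}\label{eq:box}
\log\frac1q\le n\delta,\qquad\log\frac1{\mu q}\le\frac{n\delta}\gamma .
\end{equation}

Let $P$ be uniform on $\cA$ and let $\tilde P(w)=P(w)\lambda_w/q$. Let $P_i$ and $\tilde P_i$ be the laws of $x^i(w)$ under $P$ and $\tilde P$. Each $P_i$ is a product distribution. If $P_i(x)>0$, then $\cA'=\{w\in\cA:x^i(w)=x\}$ is a nonempty product set with $\mu(\cA')=\mu P_i(x)$ and $q(\cA')=q\tilde P_i(x)/P_i(x)$. The maximality of $\cA$ gives
\begin{equation}\label{eq:wring}
\tilde P_i(x)\le P_i(x)^{1-\gamma}.
\end{equation}

\emph{Smoothing the decoder.} The operator $(\cN^{\ot n})^\dagger(T_w)$ is diagonal, so \eqref{eq:hyp} holds for the input string of $w$ with $\lambda=\lambda_w$, whenever $\lambda_w>0$. By Jensen's inequality and \eqref{eq:box}, $\mathbb E_{\tilde P}\log(1/\lambda_w)\le\log(1/q)\le n\delta$. With $S_w=\Phi_\theta^{\ot n}(T_w)$, Proposition~\ref{prop:key} gives
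\begin{equation}\label{eq:macsmooth}
-\mathbb E_{\tilde P}\Tr(\sigma_w\log S_w)\le9n\sqrt\delta\log d .
\end{equation}

Fix $J\subseteq[K]$. For $x$ with $P_i(x)>0$, define
\[
\tau_{i,x}=\sum_{x'_J}P_i(x'_J)\,\sigma_{(x'_J,x_{J^c})},\qquad D_i(x)=D(\sigma_x\|\tau_{i,x}).
\]
The state $\tau_w=\bigotimes_i\tau_{i,x^i(w)}$ depends only on $w_{J^c}$, so $\sum_{w_J}\Tr(\tau_wS_w)\le1$. Therefore
\begin{equation}\label{eq:macent}
-\mathbb E_{\tilde P}\log\Tr(\tau_wS_w)\ge H(W_J|W_{J^c})_{\tilde P}\ge\log(q|\cA|)-\sum_{j\notin J}\log|\cA_j|\ge n\sum_{j\in J}R_j-\frac{n\delta}\gamma .
\end{equation}
Here we used $\tilde P(w)\le1/(q|\cA|)$, then $\prod_{j\in J}|\cA_j|\ge\mu\prod_{j\in J}m_j$ and \eqref{eq:box}. Apply \eqref{eq:var} to $\sigma_w,\tau_w,S_w$ and average over $\tilde P$. By \eqref{eq:macsmooth} and \eqref{eq:macent},
\begin{equation}\label{eq:macrate}
\sum_{j\in J}R_j\le\frac1n\sum_{i=1}^n\sum_x\tilde P_i(x)D_i(x)+\frac\delta\gamma+9\sqrt\delta\log d .
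\end{equation}

\emph{Return to independent inputs.} Since $\tau_{i,x}\ge P_i(x)\sigma_x$, we have $0\le D_i(x)\le\log(1/P_i(x))$. Using \eqref{eq:wring} and $1-u^\gamma\le\gamma\ln(1/u)$,
\[
\sum_x(\tilde P_i(x)-P_i(x))D_i(x)\le\frac\gamma{\ln2}\sum_xP_i(x)^{1-\gamma}\ln^2\frac1{P_i(x)}\le\frac{4\gamma\log^2d}{e^2\ln2}\sum_xP_i(x)^{1-\beta},
\]
where $\beta=\gamma+1/\log d$. The last step uses $\ln y\le y^a/(ea)$ with $a=1/(2\log d)$. As $\beta\le2/\log d\le1$, the last sum is at most $|\cX|^\beta\le4$. The whole expression is thus at most $4\gamma\log^2d$.

Let $Q$ be uniform on $[n]$, and let $X$ have law $P_i$ given $Q=i$. Then $\frac1n\sum_{i,x}P_i(x)D_i(x)=I(X_J;C|X_{J^c}Q)$. Since $\delta/\gamma=4\gamma\log^2d=2\sqrt\delta\log d$, \eqref{eq:macrate} becomes
\[
\sum_{j\in J}R_j\le I(X_J;C|X_{J^c}Q)+\kappa\qquad\text{for all }J,\quad\text{where }\kappa=13\sqrt\delta\log d .
\]
Put $R'_j=\max\{R_j-\kappa,0\}$. Given $J$, let $J'=\{j\in J:R_j>\kappa\}$. If $J'$ is empty, $R'$ satisfies the constraint for $J$ in \eqref{eq:winter} trivially. Otherwise
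\[
\sum_{j\in J}R'_j\le\sum_{j\in J'}R_j-\kappa\le I(X_{J'};C|X_{J'^c}Q)\le I(X_J;C|X_{J^c}Q),
\]
where the last step is the chain rule. Hence $R'\in\cC(\cN)$ and $\Delta(R)\le\kappa$.
\end{proof}

\end{document}
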